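# Dynamics of $N$ interacting electrons in a one-dimensional crystal with impurities: every state is bound or ballistic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider any finite number of electrons in a Hubbard chain, at any interaction strength, with an arbitrary localized set of impurities. Although impurities generally destroy integrability, the type of spectrum and of propagation can be determined rigorously. There is no singular continuous spectrum, and eigenvalues accumulate only at a closed countable set of thresholds. Every wave packet is the sum of a bound part and a part that escapes with positive velocity. The mean square displacement (MSD) lies between two positive multiples of $t^2$ at long times, unless the packet is entirely bound. The proof uses a conserved charge of the perfect crystal that has the sign of the velocity on every bound cluster of electrons. Its first moment replaces the generator of dilations of continuum $N$-body theory.

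## I. Introduction

De Brito, Rodrigues and Nazareno [1] integrated numerically the motion of two Hubbard electrons on a chain. They found ballistic spreading in the perfect crystal. With a few impurities they saw trapped oscillating components and escaping tails, and in one case an MSD growing as $t^{2.05}$. Such an exponent must be transient, because of the standard ballistic upper bound [2]. The harder question is whether interaction and impurities together can produce states that are neither bound nor ballistic.

Much is known about the perfect crystal. The two-electron problem is elementary [3]. For $N$ electrons there are the Bethe ansatz [4], the bound clusters called $k$–$\Lambda$ strings [5], and Shastry's transfer matrix [6], which Murakami and Göhmann studied on the infinite line [7]. An exact propagator was obtained recently by Ishiyama, Fujimoto and Sasamoto [8]. One impurity, however, already makes the two-electron problem diffractive and can create bound states in the continuum [9].

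For a single lattice particle in a decaying potential, Damanik and Zhao [10] proved that absolutely continuous states are ballistic. For $N$ particles in the continuum, singular continuous spectrum is excluded by complex dilations [11] or by positive commutators [12], and the latter method extends to certain classes of dispersion laws [13]. A lattice has no dilations, and the total velocity changes when particles bind. To our knowledge, no earlier result determines the spectral type or the transport exponent of the Hubbard chain with impurities for general $N$.

The purpose of this work is to do so. In Sec. II we define the model and construct a conserved charge. In Sec. III we introduce the dynamical quantities and state the theorem. In Sec. IV we relate the charge to the velocity in the perfect crystal, without assuming the string hypothesis or completeness of the Bethe ansatz. In Sec. V we add the impurities and finish the proof. Section VI contains the conclusions.

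## II. The Hubbard Hamiltonian for $N$ electrons interacting in a band

In units of the hopping parameter, $H=H_0+W$, where
$$H_0=\sum_{x\in\mathbb Z,\,\sigma}(c^\dagger_{x\sigma}c_{x+1,\sigma}+{\rm h.c.})+U\sum_x\hat n_{x\uparrow}\hat n_{x\downarrow}.\tag{1}$$
A configuration $S$ is a finite set of pairs $(x,\sigma)$, with state $|S\rangle=c_S^\dagger|0\rangle$ and radius $r(S)=\max|x|$. We work in the spaces $\mathcal H_n$ of $n\le N$ electrons. Constants may depend on $N$, $U$ and $W$.

A number-conserving operator that annihilates the vacuum has a unique expansion
$$O=\sum O(S,S')\,c_S^\dagger c_{S'},\qquad 1\le|S|=|S'|\le N .$$
Each coefficient is a signed sum of at most $2^N$ matrix elements of $O$. We use two classes of such operators, both bounded.

- $O$ is *localized* if $\|O\|_c=\sum|O(S,S')|e^{c\,r(S\cup S')}$ is finite for some $c>0$.
- $O$ is *short-ranged* if it is translation invariant and $\|O\|_c=\sum|O(S,S')|e^{c\,{\rm diam}(S\cup S')}$, summed modulo translations, is finite for some $c>0$.

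**We assume only that $W$ is self-adjoint and localized.** This allows finitely many impurity levels of any depth, as in Ref. [1], exponential tails, spin flips, and local changes of the hopping or of $U$.

The map $c_x\to(-1)^xc_x$ sends $H_0(U)$ to $-H_0(-U)$. We therefore take $U>0$ in the proofs, and return to $U=0$ in Sec. V A.

### A. Bethe functions for a crystal

For $f:\mathbb Z^n\to(\mathbb C^2)^{\otimes n}$, let $y_j$ act as the shift $x_j\to x_j+1$. For a Laurent polynomial $g$ in the $y_j$, put $F(g)=(gf)(0)$. Define
$$\xi(y)=y-1/y,\quad \Delta_j=\xi(y_j)-\xi(y_{j+1}),\quad E=\sum_j(y_j+1/y_j),\quad T=\prod_jy_j .$$
Let $P_j$ exchange spins $j$ and $j+1$, and let $\Pi_j^\pm=(1\pm P_j)/2$. We call $f$, or $F$, *admissible* if
$$\Pi_j^+F(g)=0,\qquad \Pi_j^-F\big((U-\Delta_j)g\big)=0\tag{2}$$
for every $j$ and every $g$ symmetric in $y_j,y_{j+1}$.

The first condition makes $f$ a singlet at $x_j=x_{j+1}$. The restriction of $f$ to $\mathcal C=\{x_1\le\dots\le x_n\}$ thus extends to an antisymmetric wave function $\Psi_f$. At $x_j=x_{j+1}$, the action of $H_0$ differs from that of $E$ by $(U-\Delta_j)f$ in the singlet channel. The second condition therefore gives $H_0\Psi_f=\Psi_{Ef}$.

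For generic complex numbers $y_j$ and any spin vector $w_{\rm id}$, the *Bethe function*
$$f=\sum_\pi w_\pi\prod_jy_{\pi(j)}^{x_j},\qquad w_{\pi s_j}=-\mathsf R_jw_\pi,\qquad \mathsf R_j=\frac{U+\Delta_jP_j}{U+\Delta_j},\tag{3}$$
is admissible. Here $s_j$ is the adjacent transposition and $\Delta_j$ is evaluated in the ordering $\pi$. The recursion is consistent because Yang's matrix $\mathsf R$ satisfies the Yang–Baxter and inversion relations [4].

Bethe functions are *total*: a finitely supported linear functional on wave functions that annihilates all of them is zero. To see this, take $1\ll y_1\ll\dots\ll y_n$, each much larger than a high power of the preceding one. Then $\mathsf R_j\to P_j$. The leading monomial comes from the point $x\in\mathcal C$ of the support for which $(x_n,\dots,x_1)$ is lexicographically largest. Its coefficient tends to a nonzero multiple of the functional at $x$ evaluated on the arbitrary vector $w_{\rm id}$. This coefficient cannot vanish identically.

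### B. A conserved charge

We use the vacuum element of Shastry's monodromy matrix [6,7], in a parametrization for which everything can be checked directly. Let $\alpha,\beta$ satisfy
$$\xi(1/\alpha)-\xi(1/\beta)=U,\tag{4}$$
and put $\gamma=\alpha-\beta$ and $w=-1/(\alpha\beta)$. With auxiliary fermions $a_\sigma$, define for each site and spin
$$L=1+(\alpha-1)\hat n_a+(\beta-\alpha)\hat n_a\hat n_c+\gamma a^\dagger c+c^\dagger a .$$
Let $L_x=L_{x\uparrow}L_{x\downarrow}$, $G=w^{\hat n_{a\uparrow}\hat n_{a\downarrow}}$ and
$$A(\alpha,\beta)={}_a\langle0|\cdots L_xGL_{x+1}G\cdots|0\rangle_a .\tag{5}$$

In a matrix element of $A$, the auxiliary occupation of each bond is fixed by number conservation. Up to sign, the element is a product of the following weights:

- $\gamma$ for absorbing an electron and $1$ for emitting one;
- $\alpha$ for carrying an electron past a site with no electron of the same spin, and $\beta$ for carrying it past a site with one;
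- $w$ for each doubly occupied bond.

An element with $l$ occupied bonds is thus at most $C\max(|\alpha|,|\alpha/\beta|)^l$. Hence $A$ is bounded and holomorphic on the part $\Omega$ of the curve (4) where $0<|\alpha|<\min(1,|\beta|)$. On one electron it multiplies by $(1-\beta y)/(1-\alpha y)$.

The set $\Omega$ is connected. Indeed, the circles $|y|={\rm const}$ are mapped by $\xi$ to nested ellipses around $[-2i,2i]$. In the coordinate $\xi(1/\beta)$, the part $|\beta|>1$ of $\Omega$ is the plane minus two segments. The part $|\beta|<1$ is the half-plane ${\rm Re}\,\xi>-U/2$ minus one segment. The two are joined along $|\beta|=1$.

**Lemma 1.** $[H_0,A]=0$.

*Proof.* The definition of $L$ gives
$$c^\dagger L=La^\dagger-\alpha a^\dagger L,\qquad Lc^\dagger=La^\dagger-\beta a^\dagger L,$$
$$\gamma\,cL=aL-\beta La,\qquad\gamma\,Lc=aL-\alpha La .$$
For $L=L_x$, $L'=L_{x+1}$ and either spin, it follows that
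$$[c_x^\dagger c_{x+1}+{\rm h.c.},LGL']=L(a^\dagger GL'a-aGL'a^\dagger)-(a^\dagger LGa-aLGa^\dagger)L'.$$
Sum over bonds and collect the terms in which $a$ and $a^\dagger$ enclose $L_x$. In the product (5) they replace $GL_xG$ by
$$\sum_\sigma(a^\dagger GLaG-aGLa^\dagger G-Ga^\dagger LGa+GaLGa^\dagger)=G\sum_\sigma J_{-\sigma}Z_\sigma\,G .$$
For a single spin, with $\eta=1-w$, the operators on the right are $J=[\hat n_a,L]=-[\hat n_c,L]$ and
$$Z=(w^{-1}-1)a^\dagger La-(w-1)aLa^\dagger=\eta\big[(1-\hat n_a)(\alpha+(\beta-\alpha)\hat n_c)-\alpha\beta\hat n_a\big].$$
Equation (4) says that $\eta(\beta-\alpha)=U$. Comparing the entries on the four states gives
$$Z=\tfrac U2\{\hat n_c,L\}-\tfrac{\eta(\alpha+\beta)}2\{\hat n_a,L\}+\eta\alpha L .$$
Consequently
$$\sum_\sigma J_{-\sigma}Z_\sigma=-U[\hat n_{x\uparrow}\hat n_{x\downarrow},L_x]+\big[\eta\alpha(\hat n_{a\uparrow}+\hat n_{a\downarrow})-\eta(\alpha+\beta)\hat n_{a\uparrow}\hat n_{a\downarrow},\,L_x\big].$$
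The first term cancels the commutator with the interaction, and the second telescopes. At the two empty ends of a long window, the unmatched insertions act as the numbers $\pm2\alpha$ and cancel. ∎

For small $\alpha$, Eq. (4) has the two solutions $\beta=b$ and $\beta=-1/b$, where $b=\alpha+U\alpha^2+O(\alpha^3)$. We use both.

For $\beta=-1/b$, multiply the weight of each incoming electron by $b$. All weights become holomorphic at $\alpha=0$, and passing an empty site still costs a factor $\alpha$. So the coefficients in
$$b^nA(\alpha,-1/b)=\sum_r\alpha^rA_r$$
have finite range. On well separated electrons, $A_r$ acts as its *symbol* $\Phi_r(y)$, defined by
$$\sum_r\alpha^r\Phi_r(y)=\prod_j\frac{y_j+b}{1-\alpha y_j}.\tag{6}$$
The symbol of $A_r^*$ is $\Phi_r(1/y)$. Let $\mathcal A$ be the algebra generated by the $A_r$ and $A_r^*$ on $\mathcal H_n$. Let ${\rm Sym}$ be the ring of symmetric Laurent polynomials.

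**Lemma 2.** Each element of $\mathcal A$ multiplies every Bethe function by its symbol. The symbol embeds $\mathcal A$ in ${\rm Sym}$. Moreover $A_0=T$, $A_1=TH_0$, and all the operators $A(\alpha,\beta)$ and their adjoints commute.

*Proof.* Let $O$ be $A_r$ or $A_r^*$, with symbol $o$. Let $\Psi_k$ be a Bethe wave function with $y_j=e^{ik_j}$ and $k$ real. By Lemma 1, $D_k=(O-o(k))\Psi_k$ solves $H_0D_k=E(k)D_k$. It vanishes unless two electrons are within a fixed distance of each other.

Take a smooth $g$ with compact support in the set where the $\sin k_j$ are distinct. The function $\int g(k)e^{-itE(k)}D_k\,dk$ solves the Schrödinger equation. On the support of $D_k$, the gradient of each of its phases is at least ${\rm const}\,(|t|+|x|)$ for large $t$. Integration by parts shows that its norm is finite and tends to zero. The norm is conserved, so $D_k=0$.

By rationality, the same holds for generic complex $y$. The remaining statements follow from totality and analytic continuation in $\Omega$. ∎

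**Lemma 3.** Let $\beta=b$ with $\alpha>0$ small. Then $\|A-1\|=O(\alpha)$, each fixed off-diagonal element of $A$ is $O(\alpha^2)$, and $\log A$ is short-ranged.

*Proof.* Write $A=\sum\prod_I\mathcal E_I$, summed over families of disjoint intervals. Here $\mathcal E_I$ is the part of (5) in which the auxiliary modes are occupied on exactly the inner bonds of $I$.

Now $\gamma=O(\alpha^2)$. Move a factor $\alpha$ from each absorption to an emission, and assign $|w|^{1/2}$ to each end of a doubly occupied bond. Every site of $I$ then has weight $O(\alpha)$, except those lying between two doubly occupied bonds. These have weight $\alpha/\beta=1-U\alpha+\dots$ if empty, and $1+O(\alpha)$ otherwise. The two ends of $I$ give the bound $O(\alpha^2)$.

Give each site an extra weight $e^c$, with $c=U\alpha/2$. A maximal run of doubly occupied bonds, together with its two end sites, sums over its length to $O(\alpha^2)\,O(1/\alpha)=O(\alpha)$. Hence
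$$\sum_{\max I=x}e^{c|I|}\,\big\|\mathcal E_I|S\rangle\big\|_1=O(\alpha),$$
and this sum is zero unless $x$ is occupied in $S$. The weighted column sums of $A-1$ are therefore $O(\alpha)$. By the same argument so are the row sums.

The series for $\log A$ thus converges absolutely with the weight $e^{c\sum|I|}$. Disconnected families of intervals cancel in it, because $A$ restricted to two disjoint regions is a product of commuting factors. Connected terms with $\sum|I|<l$ contribute nothing to coefficients of diameter $l$. The other terms contribute at most $Ce^{-cl}$. ∎

Our charge is
$$Q=\frac{\log A-(\log A)^*}{2i},\qquad A=A(\alpha,b),\tag{7}$$
with $\alpha>0$ fixed and small in terms of $N$ and $U$. It is self-adjoint, short-ranged, and commutes with $H_0$.

## III. The dynamics

Let $\psi\in\mathcal H_N$ be normalized and $\psi_t=e^{-itH}\psi$. We follow the MSD and the probability that some electron has travelled farther than $\epsilon|t|$:
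$${\rm MSD}(t)=\sum_{x,\sigma}x^2\langle\psi_t,\hat n_{x\sigma}\psi_t\rangle,\qquad p_\epsilon(t)=\sum_{r(S)>\epsilon|t|}|\psi_t(S)|^2 .$$
Let $P_{\rm c}$ project on the orthogonal complement of the eigenvectors of $H$.

The *rest energies* are $\pm2$ for one electron, $U$ for two electrons, and ${\rm sgn}(U)\sqrt{m^2U^2+16}$ for $2m$ electrons, $m\ge1$. Let $\mathcal R_n$ be the finite set of sums of rest energies that involve $n$ electrons in all. Let $\mathcal P_k$ be the set of eigenvalues of $H$ on $\mathcal H_k$, with $\mathcal P_0=\{0\}$. The *thresholds* are
$$\mathcal T_N=\bigcup_{k<N}(\mathcal P_k+\mathcal R_{N-k}).$$

**Theorem.** For every $N\geq1$, every real $U$ and every self-adjoint localized $W$, the following hold on $\mathcal H_N$.

(a) $\mathcal T_N$ is closed and countable. Eigenvalues outside it have finite multiplicity and can accumulate only in $\mathcal T_N$.

(b) $H$ has no singular continuous spectrum. The spectral measure of a finitely supported state has a real analytic density outside $\mathcal T_N\cup\mathcal P_N$.

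(c) The whole continuous part of $\psi$ escapes with positive velocity:
$$\lim_{\epsilon\downarrow0}\ \limsup_{|t|\to\infty}\ \big|\,p_\epsilon(t)-\|P_{\rm c}\psi\|^2\big|=0 .$$

(d) Suppose ${\rm MSD}(0)<\infty$. If $P_{\rm c}\psi=0$, then ${\rm MSD}(t)=o(t^2)$. Otherwise
$$0<\liminf_{|t|\to\infty}\frac{{\rm MSD}(t)}{t^2}\le\limsup_{|t|\to\infty}\frac{{\rm MSD}(t)}{t^2}\le C\|P_{\rm c}\psi\|^2 .$$

Our main tool is the first moment of the charge. For short-ranged $O$, let $O[x]$ be obtained by multiplying each coefficient $O(S,S')$ by the midpoint of the smallest interval containing the sites of $S\cup S'$. Put
$$M=Q[x],\qquad B_0=i[H_0,M],\qquad B=i[H,M].$$
For any short-ranged $Q'$, define
$$O\star Q'=\begin{cases}i[O,Q'[x]]-(i[O,Q'])[x],&O\text{ short-ranged},\\ i[O,Q'[x]],&O\text{ localized},\\ -iQ'[x]\,O,&O\text{ a vector}.\end{cases}$$
For a vector we use the norm $\|\phi\|_c=\sum_S|\phi(S)|e^{c\,r(S)}$.

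In each case $O\star Q'$ is of the same kind as $O$, and
$$\|O\star Q'\|_c\le C\,\partial_c\big(\|O\|_c\|Q'\|_c\big)\tag{8}$$
holds coefficient by coefficient as power series in $c$. Indeed, two terms of sizes $d$ and $d'$ contribute only if they share a site, which leaves at most $4N^2$ relative positions. Each position yields a bounded number of terms, whose size and position factor are at most $d+d'$.

In particular, $B_0=H_0\star Q$ is short-ranged and $B-B_0$ is localized. If the midpoint is truncated to $[-R,R]$, then $M$ becomes bounded, while the commutator stays uniformly bounded and tends weakly to $B$ as $R\to\infty$. This gives the virial identity
$$\langle\psi,B\psi\rangle=0\quad\text{for every eigenvector }\psi\text{ of }H.\tag{9}$$

## IV. Interplay between charge and velocity for the crystalline case

Translation-invariant operators act on the *fibre* of $n$-electron wave functions that satisfy $T\psi=e^{iK}\psi$ and are square summable modulo translations. An eigenvector in a fibre is a bound cluster. Hydrodynamics [14] suggests that it carries the current $qv$, where $q$ is its charge and $v$ its velocity. We show that this product is never negative, even for eigenvalues embedded in the continuum.

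**Proposition 4.** Let $\psi$ be a normalized vector in a fibre, with $A\psi=\Phi(\alpha,\beta)\psi$ throughout $\Omega$, and let $E$ be its energy. Then $\langle\psi,B_0\psi\rangle\ge0$, with equality only if $E\in\mathcal R_n$.

*Proof.* Let $X=\sum_jx_j/n$, $v=\langle\psi,i[H_0,X]\psi\rangle$ and $Q\psi=q\psi$. Then $q=\arg\Phi$ at the point chosen in (7).

The operator $M-QX$ is translation invariant, and its matrix elements grow at most linearly with the size of the configuration. If $\psi$ decays exponentially in the relative coordinates, its commutator with $H_0$ has zero expectation. Then
$$\langle\psi,B_0\psi\rangle=qv.\tag{10}$$

For $n=1$, both $v=-2\sin K$ and $q$ have the sign of $-\sin K$, and they vanish only at $E=\pm2$. For $n=2$ and $K=\pi$ the hopping cancels, so $\psi$ is either the doubly occupied site or orthogonal to it. In the first case $q=0$ and $E=U$. We exclude this state and the case $n=1$ from now on.

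**Step 1. The cluster has $n$ finite roots.** We first show that
$$\Phi(\alpha,b)=1+o(\alpha)\qquad(\alpha\downarrow0).\tag{11}$$
By Lemma 3, $(A-1)/\alpha$ is bounded, so it is enough to test it on finitely supported vectors of the fibre. This gives a sum, over translations, of elements of size $O(\alpha^2)$.

- For $n\ge3$ the sum is finite, since the auxiliary modes carry at most two electrons across a gap.
- For $n=2$ the sum has a geometric tail of ratio $-(\alpha/\beta)e^{\pm iK}$, and is $O(\alpha^2)$ if $K\ne\pi$.
- For $n=2$ and $K=\pi$, take test vectors without double occupancy. The tail terms then have four sites of weight $O(\alpha)$, and sum to $O(\alpha^3)$.

This proves (11).

By Lemma 2, $\psi$ defines a character $\chi$ of $\mathcal A$. Let $e_0=1,e_1,\dots,e_n$ be the elementary symmetric polynomials in $y$. Equation (6) reads
$$\sum_k\Big[(-\alpha)^k\sum_r\alpha^r\Phi_r-b^{\,n-k}\Big]e_k=0 .$$
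Its Taylor coefficients are relations $\sum_k\mathsf M_{rk}e_k=0$ with $\mathsf M_{rk}\in\mathcal A$. All minors of $\mathsf M$ of order $n+1$ therefore vanish, and $\chi(\mathsf M)$ has a null vector $(e_k')\neq0$.

Put $p(z)=\sum_ke_k'(-z)^k$. Then $\Phi=p(\beta)/p(\alpha)$ near the end $\beta=-1/b$ of $\Omega$, and hence on all of $\Omega$. If $p$ vanished to order $l\ge1$ at zero, we would have $\Phi(\alpha,b)=1+lU\alpha+O(\alpha^2)$, contrary to (11). So every nonzero null vector has $e_0'\ne0$. The null space is thus a line, and the columns $k=1,\dots,n$ of $\chi(\mathsf M)$ are independent.

Cramer's rule now gives $d\in\mathcal A$ with $\chi(d)\ne0$ and $de_k\in\mathcal A$ for all $k$. Also $e_n^{-1}=T^{-1}\in\mathcal A$. Therefore $\chi$ extends to ${\rm Sym}$, where it is evaluation at a multiset $Y$ of $n$ nonzero *roots*, and
$$\Phi=\prod_{y\in Y}\frac{1-\beta y}{1-\alpha y}.\tag{12}$$
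Since $\chi(A_r^*)=\overline{\chi(A_r)}$, the multiset $1/\bar Y$ also gives a null vector. Hence $Y=1/\bar Y$.

**Step 2. The cluster is an exponential polynomial.** Regard functions $f$ as linear functionals on the module $\mathbb F$ of Laurent polynomials with spin covector coefficients. This module is finitely generated over the Noetherian ring ${\rm Sym}$. Let $\mathbb N$ be the submodule annihilated by all Bethe functions. It contains the relations (2).

Let $\mathbb P\subset\mathbb F/\mathbb N$ be spanned by the monomials $y^x$ with $x\in\mathcal C$. By totality and Lemma 2, $\mathbb P$ is an $\mathcal A$-module, and $\psi$ is a functional on it with $\psi(o\,m)=\chi(o)\psi(m)$.

Extend $\psi$ to $\mathbb M={\rm Sym}\cdot\mathbb P$ by $\psi(m)=\chi(d)^{-k}\psi(d^km)$, with $k$ large. The extension annihilates $\mathfrak m\mathbb M$, where $\mathfrak m\subset{\rm Sym}$ is the ideal of $Y$. By the Artin–Rees lemma, $\mathbb M\cap\mathfrak m^l(\mathbb F/\mathbb N)\subset\mathfrak m\mathbb M$ for some $l$. So $\psi$ extends further to a functional $f$ on $\mathbb F/\mathbb N$ that is annihilated by $\mathfrak m^l$.

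Thus $\psi=\Psi_f$, where $f$ is admissible and is a finite sum of terms (polynomial)$\,\times\,y^x$. The $y$ that occur, which we call *exponents*, are orderings of $Y$. Equivalently, $F$ is a finite combination of derivatives at the exponents, so it also acts on holomorphic germs. An exponential polynomial vanishing on $\mathcal C$ is zero, so $sf=s(Y)f$ for all $s\in{\rm Sym}$.

Square summability in the gaps $x_{l+1}-x_l$ forces
$$|y_1\cdots y_l|>1\qquad(1\le l<n)\tag{13}$$
for every exponent, as one sees by isolating it with difference operators. In particular $\psi$ decays exponentially, and (10) applies.

**Step 3. The roots lie on one line.** Every admissible exponential polynomial obeys an *exchange rule*: if $y$ is an exponent and $\Delta_j(y)\ne U$, then $s_jy$ is an exponent.

Suppose otherwise. A symmetric $g$ can be given any jet at $y$ and zero jets at the other exponents. Since $U-\Delta_j$ is invertible at $y$, Eq. (2) then annihilates the part of $F$ at $y$, which is a contradiction.

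If the numbers $\xi(y)$, $y\in Y$, fell into several classes modulo $U$, we could move either one class or its complement to the front. This contradicts (13), because $\prod_Yy=e^{iK}$. Using also $Y=1/\bar Y$, we conclude that
$$\xi(y)=u+2i\Lambda,\qquad u\in\tfrac U2\mathbb Z,$$
with one real number $\Lambda$ for all roots. We call $u$ the *level* of the root.

**Step 4. Multiplicities.** Let $y_\pm(u)$ be the two solutions at level $u$, with $y_+y_-=-1$ and $|y_+|\ge1$. Let $m_\pm(u)$ be their multiplicities in $Y$. If $y_+=y_-=\pm i$, assign half of the multiplicity to each. The two solutions have modulus one only when $u=0$ and $|\Lambda|\le1$. Outside this case, $Y=1/\bar Y$ gives $m_+(u)=m_-(-u)$.

The function (12) has no pole in $\Omega$. Comparing the orders of its numerator and denominator at $(1/\alpha,1/\beta)=(y_+(u+U),y_\mp(u))$ gives
$$m_+(u+U)\le m_-(u),\tag{14}$$
$$m_+(u+U)\le m_+(u)\qquad(u>-U/2).\tag{15}$$
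Here (14) holds provided $|y_+(u+U)|>1$. At $\pm i$ the function $\xi$ is two-to-one, which accounts for the halving.

If $|\Lambda|\le1$, there is also no pole at the boundary points $(1/\alpha,1/\beta)=(y_\pm(0),y_-(-U))$. Near these points the elements of $A$ stay bounded. Those between configurations separated by a gap vanish for $n\ge3$, and decay geometrically for $n=2$ because $|\alpha/\beta|<1$. Exponential decay of $\psi$ therefore keeps $\langle\psi,A\psi\rangle$ bounded. It follows that
$$m_\pm(0)\le m_-(-U)=m_+(U)\le m_\pm(0).$$
So $m_+(u)=m_-(-u)$ and (14) hold for all $u$.

Reflecting (14) gives the opposite inequality. Together with (15), we obtain
$$m_-(u)=m_+(u+U),\qquad \mu(u):=m_+(u)-m_-(u)\ge0\quad(u>0).\tag{16}$$
The function $\mu$ is odd. It is not identically zero, and summation by parts gives $\sum_{u>0}u\,\mu(u)=Un/4$.

Thus $Y$ consists of two kinds of pairs:

- *neutral pairs* $\{y,-1/y\}$;
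- for each $u>0$, $\mu(u)$ *active pairs* $\{y,1/\bar y\}$, with $y=y_+(u)=e^{\rho+i\theta}$.

There is at least one active pair. For each of them,
$$\rho>0,\quad|\theta|<\pi/2,\quad u=2\sinh\rho\cos\theta,\quad\Lambda=\cosh\rho\sin\theta .$$

**Step 5. The velocity.** We shift all the $\xi(y_j)$ by a common infinitesimal amount. Let $\partial$ act as $d/d\xi$ on germs at the roots. At a root $\pm i$, write the germ as $g_0(\xi)+y\,g_1(\xi)$ and differentiate $g_0$ and $g_1$. In both cases $[\partial,\xi]=1$.

The operator $\sum_j\partial_j$ commutes with permutations and with the $\Delta_j$. So $F'=F\circ\sum_j\partial_j$ is admissible, and its exponents are among those of $F$. Its wave function $\psi'$ satisfies
$$(H_0-E)\psi'=\dot E\psi,\qquad(T-e^{iK})\psi'=i\dot Ke^{iK}\psi,\tag{17}$$
where
$$\dot E=\sum\frac{d(y+1/y)}{d\xi},\qquad i\dot K=\sum\frac{d\log y}{d\xi},$$
with both sums over the roots other than $\pm i$. If $\pm i$ is not a root, this is the Leibniz rule.

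Suppose that one of $\pm i$ is a root. Its multiplicity is $2m$, with $m=m_+(U)$. The extra terms in (17) have the form $F\circ\sum_jZ_j$, where $Z$ is $[\partial,y+1/y]$ or $y^{-1}[\partial,y]$ at that root, and zero at the others. In the basis $1,y$, both are $2\times2$ matrix functions of $\xi$. Both are traceless, because multiplication by $y+1/y$ has trace zero and multiplication by $y$ has determinant $-1$. We show that these extra terms vanish.

The functional $F\circ\sum_jZ_j$ is admissible. By the exchange rule, it suffices to show that it vanishes at orderings with nonincreasing levels. There the $2m$ variables at $\pm i$ are consecutive, and for them (2) says $F\circ\mathsf R_js_j=-F$.

The operators $\mathsf R_js_j$ generate a representation $\pi\mapsto\mathsf R_\pi\pi$ of the symmetric group. Each $\mathsf R_\pi$ is a matrix function of the $\xi(y_j)$, equal to $1$ at the point. The sum $\mathcal G=\sum_\pi\mathsf R_\pi$ is therefore invertible there. It satisfies $\mathsf R_\pi\pi\,\mathcal G=\mathcal G\pi$ and commutes with the $Z_j$. Hence $F\circ\mathcal G$ is antisymmetric in these $2m$ variables.

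Since $\prod_{y\in Y}(y_j-y)$ annihilates $F$, each variable ranges over the $2m$-dimensional space of germs modulo $(\xi-2i\Lambda)^m$. So $F\circ\mathcal G$ is a determinant in these variables. The operator $\sum_jZ_j$ multiplies it by $m\,{\rm tr}\,Z=0$. This proves (17).

By (17), $\psi'-i\dot KX\psi$ belongs to the fibre, and $H_0-E$ maps it to $\dot E\psi-\dot K\,i[H_0,X]\psi$. Pairing with $\psi$ gives $\dot E=\dot Kv$. Neutral pairs contribute to neither $\dot E$ nor $\dot K$. An active pair contributes
$$\frac{\cosh\rho\cos\theta}{|\cosh(\rho+i\theta)|^2}>0\ \text{ to }i\dot K,\qquad\frac{-2\sin\theta\cos\theta}{|\cosh(\rho+i\theta)|^2}\ \text{ to }i\dot E .$$
Therefore $v$ is a convex combination of the numbers $-2\Lambda/\cosh^2\rho$. It has the sign of $-\Lambda$.

**Step 6. The charge.** By (4),
$$\prod_\pm\big(1-\alpha y_\pm(u+U)\big)=\frac\alpha\beta\prod_\pm\big(1-\beta y_\pm(u)\big).$$
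With (16), this reduces (12) to
$$\Phi=\Big(\frac\beta\alpha\Big)^{n/2}\prod_{\rm active}\frac{(1-\beta y)(1+\alpha/y)}{(1+\beta\bar y)(1-\alpha/\bar y)} .$$
Take $\beta=b>\alpha>0$. Since $0<{\rm Re}\,y\le u+1\le UN/4+1$, each factor is $1+O(\alpha)$, uniformly in $\Lambda$. For small $\alpha$, $q$ is thus the sum of their principal arguments.

Each argument equals that of $(1-\beta^2y^2)(1-\alpha^2/y^2)$. The imaginary part of this number is
$$-(\beta^2e^{2\rho}-\alpha^2e^{-2\rho})\sin2\theta .$$
So $q$ also has the sign of $-\Lambda$, and $qv>0$ unless $\Lambda=0$.

If $\Lambda=0$, an active pair at level $u=mU/2$ has energy $4\cosh\rho=\sqrt{m^2U^2+16}$. Neutral pairs have energy zero. By the sum rule after (16), the numbers $2m$ add up to $n$. Hence $E\in\mathcal R_n$. ∎

## V. $N$ electrons in a crystal with impurities

### A. A positive commutator

We follow the induction over clusters of Refs. [12], in the algebraic spirit of Ref. [15].

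A *$\lambda$-state* of $H$ is a state $\omega$ on the algebra of all bounded operators with $\omega((H-\lambda)^2)=0$. We say that a pair $(H,B)$ is *positive off* a set $\mathcal Z$ if every $\lambda$-state has $\omega(B)\ge0$, with equality only for $\lambda\in\mathcal Z$. Three facts will be used.

*(i) Sharpening.* Let $\mathcal N$ be a commutative $C^*$-algebra commuting with $H$. In the GNS representation of a $\lambda$-state $\omega$, let $P$ project on $\ker(H-\lambda)$, and suppose that $PBP$ commutes with $\mathcal N$. Then some $\lambda$-state $\omega'$ is multiplicative on $\mathcal N$ and has $\omega'(B)\le\omega(B)$.

To obtain it, take a character of the algebra generated by $\mathcal N$ and $PBP$ on the range of $P$, at the bottom of the spectrum of $PBP$. Extend it to a state and compose with $O\mapsto POP$.

*(ii) Independent subsystems.* If $(H_1,B_1)$ and $(H_2,B_2)$ are positive off $\mathcal Z_1$ and $\mathcal Z_2$, then $(H_1+H_2,B_1+B_2)$ on the tensor product is positive off $\mathcal Z_1+\mathcal Z_2$.

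Indeed, $H_1=\lambda-H_2$ on the range of $P$, so $H_1$ commutes there with both $PB_1P$ and $PB_2P$. By (i) we may assume that $H_1$ and $H_2$ are both sharp. We then restrict the state to each factor.

*(iii) Localization.* Let $g_1,g_2,\dots$ be the gaps of a configuration. For $H_0$ we use the gaps between the ordered positions. For $H$ we use the gaps between $0$ and the ordered numbers $|x_j|$. Let $\vartheta$ increase smoothly from $0$ on $[0,1]$ to $\pi/2$ on $[2,\infty)$, and put
$$J_0=\prod_l\cos\vartheta(g_l/R),\qquad J_k=\sin\vartheta(g_k/R)\prod_{l<k}\cos\vartheta(g_l/R).$$
Then $\sum_kJ_k^2=1$, and the commutators of the $J_k$ with our operators tend to zero as $R\to\infty$.

On the support of $J_k$, $k\ge1$, the electrons form two groups at distance at least $R$. There the Hamiltonian and the commutator act, up to $o(1)$, as sums over the two groups. For $H$, the inner group carries $(H,B)$ and the outer group carries $(H_0,B_0)$.

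Taking weak-$*$ limits of $\omega(J_k\,\cdot\,J_k)$, we write $\omega(B)$ as a sum of contributions whose masses add up to one. Those with $k\ge1$ are multiples of $\lambda$-states of two independent subsystems. Since $J_0$ increases with $R$, the functionals $\omega(J_0\,\cdot\,J_0)$ converge in norm. We call their limit the *compact part* of $\omega$.

**Proposition 5.** On $\mathcal H_n$, the pair $(H_0,B_0)$ is positive off $\mathcal R_n$, and $(H,B)$ is positive off $\mathcal T_n\cup\mathcal P_n$. If $\lambda\notin\mathcal T_n$, every $\lambda$-state of $H$ that vanishes on compact operators has $\omega(B)>0$.

*Proof.* We use induction on $n$, starting with the crystal.

Let $\mathcal N$ be generated by $T$, $H_0$, and the operators $\log A(\alpha,b)$ for all small $\alpha>0$. The translation $T$ commutes with $B_0$. Also
$$[\log A,B_0]=i\big[H_0,[\log A,M]\big],$$
where $[\log A,M]$ is bounded by (8). Thus (i) applies, and we may assume that $\omega$ is multiplicative on $\mathcal N$, with $\omega(T)=e^{iK}$.

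Now apply (iii). The split contributions are covered by (ii) and the induction hypothesis, since $\mathcal R_k+\mathcal R_{n-k}\subset\mathcal R_n$.

For translation-invariant $O$, the operator $J_0OJ_0$ is a finite matrix of continuous functions of $T$. On such $O$, the compact part is therefore given by a positive trace-class operator in the fibre $K$. Its range consists of joint eigenvectors of $\mathcal N$, because $J_0$ asymptotically commutes with $\mathcal N$. By analytic continuation, these are eigenvectors of $A$ throughout $\Omega$. Proposition 4 then gives the first assertion.

For $H$, apply (iii) directly. By (ii) and induction, the split contributions are nonnegative, and those of nonzero mass are positive unless $\lambda\in\mathcal T_n$. Now $J_0$ has finite rank, so the compact part is a positive trace-class operator on $\ker(H-\lambda)$. It contributes zero by (9). It is absent if $\lambda\notin\mathcal P_n$ or if $\omega$ vanishes on compact operators. ∎

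For $U=0$, take instead $Q=\sum_j(-2\sin k_j)$. Then $B_0=\sum_j4\sin^2k_j$, the first assertion is immediate, and everything else in this section is unchanged.

*Proof of (a).* Suppose that an infinite orthonormal sequence of eigenvectors has eigenvalues tending to $\lambda$. A weak-$*$ limit point is a $\lambda$-state that vanishes on compact operators, and it has $\omega(B)=0$ by (9). So $\lambda\in\mathcal T_N$.

The set $\mathcal T_N$ is countable. It is closed because the accumulation points of $\mathcal P_k$ lie in $\mathcal T_k$, and $\mathcal T_k+\mathcal R_{N-k}\subset\mathcal T_N$. ∎

For $\lambda\notin\mathcal T_N\cup\mathcal P_N$ we also obtain the Mourre estimate
$$B+C(H-\lambda)^2\ge\kappa>0\tag{18}$$
for some $C$ and $\kappa$. Otherwise, a limit of vectors violating (18) with $C=1/\kappa\to\infty$ would be a $\lambda$-state with $\omega(B)\le0$.

### B. Complex deformation

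The usual Mourre theorem needs more regularity than we have, since $[B,M]$ need not be bounded. We avoid this by letting the charge itself evolve, as in the boost deformation of Bargheer, Beisert and Loebbert [16]. We then argue as in the spectral deformation method [11,17].

For a finitely supported vector $\phi$, solve
$$\frac{dO(\zeta)}{d\zeta}=O(\zeta)\star Q(\zeta),\qquad O=Q,\ H_0,\ W,\ \phi,\tag{19}$$
in powers of $\zeta$, with the given objects as initial values.

Choose $c_0>0$ such that all four have finite norm $\|\cdot\|_{c_0}$. By (8), the sum of their norms is majorized, as a series in $c$ and $\zeta$, by the solution of
$$\partial_\zeta m=C\,\partial_c(m^2),\qquad m(c,0)=\frac{m_0}{1-c/c_0},$$
where $m_0$ is the sum of the initial norms at $c_0$. This solution is analytic near $(0,0)$ by the Cauchy–Kovalevskaya theorem. So (19) has a holomorphic solution for small $\zeta$, with finite norms for some $c>0$. By linearity in $\phi$, the radius does not depend on $\phi$, and $\|\phi(\zeta)\|\le C\|\phi\|_{c_0}$.

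Put $M(\zeta)=Q(\zeta)[x]$. Its Taylor coefficients are symmetric operators. The commutator $\Xi=[H_0(\zeta),Q(\zeta)]$ satisfies
$$\Xi'=i[\Xi,M]-i[\Xi[x],Q],\qquad \Xi(0)=0,$$
so all its Taylor coefficients vanish. Hence $H(\zeta)=H_0(\zeta)+W(\zeta)$ obeys $H'=i[H,M]$, while $\phi'=-iM\phi$.

It follows that $\langle\tilde\phi(\bar\zeta),H(\zeta)^k\phi(\zeta)\rangle$ is independent of $\zeta$, for finitely supported $\phi$ and $\tilde\phi$. All vectors in this computation decay exponentially, so there is no problem of domains. For large $|z|$, therefore,
$$\langle\tilde\phi,(H-z)^{-1}\phi\rangle=\langle\tilde\phi(\bar\zeta),(H(\zeta)-z)^{-1}\phi(\zeta)\rangle.\tag{20}$$

*Proof of (b).* Fix $\lambda\notin\mathcal T_N\cup\mathcal P_N$ and take $\zeta=-i\varepsilon$, so that $H(\zeta)=H-i\varepsilon B+O(\varepsilon^2)$. Let $|{\rm Re}\,z-\lambda|\le\delta$ and ${\rm Im}\,z\ge0$.

For a unit vector $\varphi$, put $\nu=\|(H(\zeta)-z)\varphi\|$. Taking the imaginary part of the expectation, and using that $H$ is self-adjoint, we find
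$$\nu\ge\varepsilon\langle\varphi,B\varphi\rangle-O(\varepsilon^2),\qquad\|(H-\lambda)\varphi\|\le\nu+\delta+O(\varepsilon).$$
For small $\varepsilon$ and $\delta$, these inequalities and (18) force $\nu\ge\varepsilon\kappa/2$. The same bound holds for the adjoint. So $H(\zeta)-z$ has a uniformly bounded inverse in this half-strip, and in a small disc around $\lambda$.

Equation (20) thus continues the resolvent matrix elements from the upper half-plane across $\lambda$. The choice $\zeta=i\varepsilon$ does the same from below. By Stone's formula, the spectral measure of the pair $\tilde\phi,\phi$ has a density that is holomorphic in a fixed disc around $\lambda$. It is bounded there by $C\|\tilde\phi\|_{c_0}\|\phi\|_{c_0}$.

Finitely supported vectors are dense, and the closed countable set $\mathcal T_N\cup\mathcal P_N$ carries no continuous measure. This proves (b). ∎

### C. Propagation

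*Proof of (c).* We take $t>0$; negative times are treated in the same way. Let $I$ be a compact interval disjoint from $\mathcal T_N\cup\mathcal P_N$, and let $\phi$ be finitely supported. The spectral density of the pair $|S\rangle,\phi$ is holomorphic within some distance $2\delta<1$ of $I$, and is bounded there by $Ce^{c_0r(S)}$.

Let $g_t$ be the indicator of $I$ convolved with a Gaussian of variance $1/t$. Then
$$|g_t(\lambda-is)|\le e^{ts^2/2-t\,{\rm dist}(\lambda,I)^2/2}.$$
In the spectral integral of $e^{-it\lambda}g_t(\lambda)$, push the part within distance $\delta$ of $I$ down to ${\rm Im}\,\lambda=-\delta$. The horizontal piece, the two vertical pieces and the remaining spectrum each give a factor at most $e^{-t\delta^2/2}$. Thus
$$|\langle S|e^{-itH}g_t(H)\phi\rangle|\le Ce^{c_0r(S)-t\delta^2/2}.$$

Only polynomially many configurations have $r(S)\le\epsilon t$, and $g_t(H)\phi\to1_I(H)\phi$. For $\epsilon<\delta^2/(2c_0)$, the weight of $e^{-itH}1_I(H)\phi$ in this region therefore tends to zero.

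The vectors $1_I(H)\phi$ span a dense subspace of the range of $P_{\rm c}$. The orbit of $(1-P_{\rm c})\psi$ is relatively compact, so its weight outside the region tends to zero. Together these facts give (c). ∎

*Proof of (d).* The lower bound follows from (c) and ${\rm MSD}(t)\ge\epsilon^2t^2p_\epsilon(t)$.

For the upper bound we use the standard argument [2]. Let $|x|=(\sum_jx_j^2)^{1/2}$. The operator $V=i[H,|x|]$ is bounded, and
$$\frac{\sqrt{{\rm MSD}(t)}}{|t|}=\|V_t\psi\|+O(1/|t|),\qquad V_t=\frac1t\int_0^te^{isH}Ve^{-isH}ds .$$
For an eigenvector $\varphi$, the vector $V_t\varphi$ tends to the projection of $V\varphi$ on the same eigenspace. This projection is zero, as one sees by truncating $|x|$. Hence $V_t(1-P_{\rm c})\psi\to0$, and (d) follows with $C=\|V\|^2$. ∎

## VI. Conclusions

For any finite number of electrons, any interaction strength and any localized impurities, a wave packet in the Hubbard chain has only two components. One is a superposition of bound states and moves almost periodically. The other has absolutely continuous spectrum, and in it at least one electron escapes with positive velocity. No state with a continuous component can be diffusive, subdiffusive or follow any other anomalous power law.

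For the two electrons of Ref. [1], this gives the long-time picture for all $U$, all impurity depths and all packet widths. The probability that both electrons stay near the impurities, in the sense of part (c), is exactly the weight of the bound states. Whenever that weight is less than one, the exponent of the total MSD is exactly $2$.

We have not proved that ${\rm MSD}(t)/t^2$ converges, nor that the scattering channels are asymptotically complete. Our constants depend on $N$, so the result says nothing about finite electron density.
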